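# Quasipolynomial hitting sets for general noncommutative circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic quasipolynomial-time black-box identity test for noncommutative arithmetic circuits of polynomial degree, over every field. For circuits of size and degree at most $N$, we construct a hitting set of $2^{O(\log^8N)}$ tuples of matrices of dimension $N^{O(1)}$. Such tests were previously known only for restricted models, such as branching programs and circuits with few parse trees. The main step is a multiplicity estimate: a polynomial computed by a small circuit cannot vanish to high order at a generic periodic point. The proof uses one external result, OpenAI's Euclidean Pricing Theorem.

## 1. Introduction

A *noncommutative circuit* has input gates labelled by variables or field constants, and addition and multiplication gates with two ordered inputs. It computes an element of the free algebra $\mathbb F\langle x_1,\dots,x_n\rangle$. Its size is its number of gates. Identity testing asks whether the output is zero. Logarithms are to base 2.

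### Previous results

For **algebraic branching programs** (ABPs) the problem is well understood.

- Raz and Shpilka [RS] gave a deterministic polynomial-time white-box test.
- Arvind, Joglekar and Srinivasan [AJS] used Hadamard products to show that the problem is $\mathrm{C_=L}$-complete over $\mathbb Q$.
- Forbes and Shpilka [FS] gave quasipolynomial hitting sets. Polynomial-size hitting sets for formulas and ABPs were found in 2026 [OAI1, B+, Lu].

**Circuits** are exponentially stronger than ABPs [Nis]. Bogdanov and Wee [BW] gave a randomized polynomial-time test for circuits of polynomial degree in 2005, and its derandomization has remained open. The Hadamard approach meets an obstacle here: testing whether the Hadamard product of two circuits vanishes is coNP-hard [AJS]. Efficient deterministic tests were known for sparse polynomials [AMS] and for circuits with few parse trees [LMP, LLS, ST].

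In November 2026, Anthropic and OpenAI proved lower bounds of up to $n^{\Omega(\log n/(\log\log n)^2)}$ for commutative circuits. Liu, Sra and Raz then proved exponential lower bounds for noncommutative circuits. See [Raz] for an account of both developments.

Neither result gives a quasipolynomial test by the known hardness-to-randomness arguments. With the commutative bounds, the Kabanets–Impagliazzo generator [KI] gives hitting sets of size about $2^{2^{\tilde O(\sqrt{\log N})}}$, which is the best previous bound I know. The noncommutative bounds cannot be used in that generator, because its substitutions destroy the order of the variables.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. For every $N\ge2$ there are square matrices $X_1(\alpha),\dots,X_N(\alpha)$ of dimension at most $N^C$, whose entries are integer polynomials of degree at most $N^C$ in at most $C\log^7N$ commuting variables $\alpha$, such that:

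1. For every field $\mathbb F$ and every nonzero $f\in\mathbb F\langle x_1,\dots,x_N\rangle$ of degree at most $N$ with a circuit of size at most $N$, the matrix $f(X_1(\alpha),\dots,X_N(\alpha))$ over $\mathbb F[\alpha]$ is nonzero.
2. Given $N$ and values for $\alpha$, the matrices can be computed with $N^{O(1)}$ ring operations.

Letting $\alpha$ range over a grid with side $N^{C+1}+1$ gives the following.

**Corollary 2.** Over every field, noncommutative circuits of size and degree at most $N$ have an explicit hitting set of $2^{O(\log^8N)}$ matrix tuples of dimension $N^{O(1)}$. Hence they have a deterministic identity test using $2^{O(\log^8N)}$ field operations. For a small finite field, the grid is taken in an extension of degree $O(\log N)$.

The next consequence derandomizes an algorithm of Makarov [Mak] in quasipolynomial time.

**Corollary 3.** Given two context-free grammars in Chomsky normal form and $D$ in unary, one can decide in deterministic quasipolynomial time whether every word of length at most $D$ has the same number of parse trees in both. For unambiguous grammars, this decides equivalence up to length $D$.

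The technical core concerns two variables. Identify a word of length $d$ in $x_0,x_1$ with the commutative monomial $y^T=\prod_{p\in T}y_p$, where $T\subseteq[d]$ is the set of positions carrying $x_1$. A homogeneous polynomial of degree $d$ then becomes a multilinear polynomial $P(y_1,\dots,y_d)$. Given a period $\ell$, the *colour* of position $p$ is $c(p)=p\bmod\ell$.

**Theorem 4 (multiplicity estimate).** There is an absolute constant $C_0$ with the following property. Let $P\ne0$ correspond to the degree-$d$ component of a polynomial computed by a circuit of size $s$ over a field $K$, where $d\ge1$. Let $0<\rho\le1$, and suppose
$$\ell\ \ge\ C_0\,\rho^{-2}\,(\log d)^4\,\log(sd)\,\log(2\ell).$$
Let $\alpha_c$, for $c\in\mathbb Z/\ell$, be indeterminates over $K$. Then
$$P(y_1+\alpha_{c(1)},\dots,y_d+\alpha_{c(d)})$$
has a monomial in $y$ of degree at most $\rho d$.

### Outline

The monomials of least degree after the shift satisfy an exchange property (§6). If that degree is large, a short adaptive search finds two large families of exchanges that cross each other (§4). A shattering argument then finds many crossing exchanges that can be switched on and off independently (§5). The pricing theorem shows that every polynomial with such a support is hard, whatever its coefficients (§3). This proves Theorem 4.

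After the shift, therefore, some monomial is a word with few occurrences of $x_1$. A finite transducer compresses this word and increases the circuit size only slightly. Repeating the two steps produces a nonzero constant term (§7).

Several ideas are borrowed. Shifting to obtain a monomial of small support comes from [ASS], and automata are used as matrix substitutions in [AMS]. Lemma 5 is a variant of a decomposition in [HWY]. The price calculation adapts the wire construction of [OAI2, Raz]. The count of shattered sets follows Pajor's proof of the Sauer–Shelah lemma [Paj].

## 2. Preliminaries

### Width

A multilinear polynomial $P\in K[y_1,\dots,y_d]$ has *width at most $w$* if, for each interval $I\subseteq[d]$, there is a space $V_I$ of multilinear polynomials in $(y_p)_{p\in I}$ such that $\dim V_I\le w$, $P\in V_{[d]}$, and
$$V_I\subseteq\sum_{I=I'\sqcup I''}V_{I'}V_{I''}\qquad\text{whenever }|I|\ge2. \tag{1}$$
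The sum is over splittings of $I$ into two nonempty intervals.

Width is subadditive. It does not increase under field extension, scalar multiplication, or substitutions $y_p\mapsto a_py_p+b_p$.

The degree-$d$ component of a circuit of size $s$ has width at most $s$. To see this, let $V_I$ be spanned by the degree-$|I|$ components of all gates, written in the positions of $I$. Then (1) follows by induction on the gates, since at a product gate
$$(gh)_e=g_0h_e+g_eh_0+\sum_{0<j<e}g_jh_{e-j}$$
and $g_0,h_0$ are scalars.

**Lemma 5.** Let $P$ have width at most $w$, and mark at least $\kappa\ge1$ disjoint nonempty intervals of $[d]$. Then $P$ is a sum of at most $d^2w$ products $g(y_J)\,h(y_{[d]\setminus J})$ of multilinear polynomials. Here each $J$ is an interval that entirely contains between $\kappa$ and $2\kappa-1$ marked intervals.

*Proof.* Let $n(I)$ count the marked intervals contained in $I$. If $n(I)\ge2\kappa$ and $I=I'\sqcup I''$, then $n(I')+n(I'')\ge2\kappa-1$, so one part contains at least $\kappa$ marked intervals. Starting with $[d]$, apply (1) repeatedly to that part until reaching an interval $J$ with $\kappa\le n(J)\le2\kappa-1$. Then collect terms according to $J$ and a basis of $V_J$. ∎

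### Euclidean prices

A *placed tensor* is a tensor with a point of $\mathbb R^2$, called a site, assigned to each index. Several indices may share a site. For finite $S\subset\mathbb R^2$ put
$$\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{v\in S}\langle g,v\rangle,$$
where $g$ is a standard Gaussian vector.

**Euclidean Pricing Theorem** ([OAI2]; we use the statement in [Raz, §4.3, Theorem 2]). Over every field there is a function $H$ on placed tensors, finite on nonzero tensors and equal to $-\infty$ on zero tensors, with these properties.

- **(P1)** $H(T\otimes T')=H(T)+H(T')$ for tensors on disjoint index sets.
- **(P2)** Applying, at each site, a linear map to the tensor product of the factors at that site does not increase $H$. A site whose factor is one-dimensional may be deleted without changing $H$.
- **(P3)** The tensor $\sum_{j=1}^M e_j\otimes\dots\otimes e_j$, with one index at each point of $S$, has price $\delta(S)\log M$. We call it a *shared label*, or a *wire* if $|S|=2$.
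- **(P4)** If $T_1,\dots,T_m$ have the same format and placement, with site set $S$, then $H(\sum_jT_j)\le\max_jH(T_j)+\delta(S)\log m$.

We need three facts about $\delta$.

- For two points, $\delta$ is their distance.
- For three points, $\delta$ is half the perimeter. Indeed, the expected maximum is half the expected range, and the range of three reals is half the sum of their pairwise distances.
- For the four points $(\pm1,0),(0,\pm1)$, we have $\delta\le\sqrt{2\pi}\,\mathbb E(|g_1|+|g_2|)=4$.

## 3. Supports that force large width

Fix $k=112$. A *crossing pattern* consists of disjoint nonempty intervals $I_1<\dots<I_{4k}$ in $[d]$ and a pairing $\sigma\leftrightarrow\sigma^*$ of their indices. Divide the indices into four consecutive quarters of size $k$. The pairing must match the first quarter with the third, and the second with the fourth.

Let $\mathcal B$ be a family of subsets of $[d]$, and let $T_0\in\mathcal B$. A *box of size $a$* in $\mathcal B$ around $T_0$ consists of a crossing pattern and sets $A_\sigma=A_{\sigma^*}$ of $2a$ colours, disjoint for different pairs, with the following property. For every $u:\bigcup_\sigma A_\sigma\to\{0,1\}$ there is $T\in\mathcal B$ such that, for all $\sigma$ and $c\in A_\sigma$, the part of $T\triangle T_0$ of colour $c$

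- is empty if $u_c=0$;
- consists of one point of $I_\sigma$ and one point of $I_{\sigma^*}$ if $u_c=1$.

Nothing is required of the other colours. Call $\mathcal B$ *balanced* if, for each colour, all its members have the same number of points of that colour.

**Proposition 6.** Let $P=\sum_{T\in\mathcal B}P_T\,y^T$ with every $P_T\ne0$. If $\mathcal B$ is balanced and contains a box of size $a$, and $P$ has width at most $w$, then $a\le4\log(d^2w)$.

*Proof.* Put $M=2^a$ and adjoin indeterminates $\theta_1,\dots,\theta_d$ to the field.

**Step 1: extracting a tensor.** Call $T$ *admissible* if, for each $\sigma$, every point of $T\triangle T_0$ with colour in $A_\sigma$ lies in $I_\sigma\cup I_{\sigma^*}$. Let $n_\sigma(T)\in\mathbb N^{A_\sigma}$ count, by colour, the points of $(T\triangle T_0)\cap I_\sigma$. For $u_\sigma\in\{0,1\}^{A_\sigma}$ define
$$\Phi_P(u_1,\dots,u_{4k})=\sum_{\substack{T\text{ admissible}\\ n_\sigma(T)=u_\sigma\text{ for all }\sigma}}P_T\,\theta^T .$$
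The monomials $\theta^T$ are distinct, so nothing cancels.

Since $\mathcal B$ is balanced, $T\triangle T_0$ has an even number of points of each colour. A nonzero entry must therefore have $u_\sigma=u_{\sigma^*}$ for all $\sigma$. Conversely, the box makes every such entry nonzero.

Split each $A_\sigma$ into two halves and write $u_\sigma=(z_\sigma,\xi_\sigma)\in[M]^2$, naming the halves in opposite orders at $\sigma$ and $\sigma^*$. Then
$$\Phi_P=Q(\xi)\cdot W,\qquad W=\prod_{\sigma=1}^{4k}[\,z_\sigma=\xi_{\sigma^*}],$$
where $Q$ is a nowhere-zero function of $\xi=(\xi_\sigma)_\sigma$.

Place the indices of the four quarters at $(1,0),(0,1),(-1,0),(0,-1)$, in that order. Then $W$ is a product of $4k$ wires of length 2, so $H(W)=8ka$.

**Step 2: decomposing $W$.** Apply Lemma 5 to the intervals $I_\sigma$ with $\kappa=56$. The formula for $\Phi_P$ is linear in $P$, so consider one product $g(y_J)h(y_{[d]\setminus J})$. Let $\mathcal J=\{\sigma:I_\sigma\subseteq J\}$.

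Admissibility is a separate condition on each position. Each count $n_\sigma$ is the sum of a contribution from $J$ and one from its complement. At most two intervals $I_\sigma$ meet both sets, and the contributions of $J$ to these two counts take at most $(M^2)^2$ relevant values. Hence
$$\Phi_{gh}=\sum_{e\in[M^4]}G(z_{\mathcal J},\xi_{\mathcal J},e)\;G'(z_{\mathcal J^c},\xi_{\mathcal J^c},e)$$
for some functions $G,G'$. Divide by $Q(\xi)$ and absorb this factor into $G'$. It follows that $W$ is a sum of at most $d^2w$ tensors of the form
$$\Psi=\sum_{e\in[M^4]}G(z_{\mathcal J},\xi_{\mathcal J},e)\;G''(z_{\mathcal J^c},\xi,e).$$

**Step 3: pricing a summand.** The set $\mathcal J$ consists of between 56 and 111 consecutive indices. Thus $i$ of them lie at a unit vector $v$ and $j$ at an orthogonal unit vector $v'$, where $i\ge j\ge0$ and $i\ge28$.

Use the auxiliary sites $0$ and $v/3$, and take the tensor product of the following:

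- for $\sigma\notin\mathcal J$, wires carrying $z_\sigma$ and $\xi_\sigma$ from their site to $0$;
- for $\sigma\in\mathcal J$, a wire carrying $z_\sigma$ from its site to $v/3$;
- for $\sigma\in\mathcal J$, a label $\xi_\sigma$ shared among its site, $0$ and $v/3$;
- a wire of dimension $M^4$ between $0$ and $v/3$.

Applying the functional $G$ at $v/3$ and the functional $G''$ at $0$ gives $\Psi$. In units of $a=\log M$, the costs are:

| Source | Cost |
|---|---|
| each $\sigma\notin\mathcal J$ | $2$ |
| each $\sigma\in\mathcal J$ at $v$ | $\frac23+1=2-\frac13$ |
| each $\sigma\in\mathcal J$ at $v'$ | $\frac{\sqrt{10}}3+\frac12\left(1+\frac13+\frac{\sqrt{10}}3\right)<2+\frac14$ |
| the last wire | $\frac43$ |

By (P1)–(P3),
$$H(\Psi)\le a\left(8k-\tfrac i3+\tfrac j4+\tfrac43\right)\le a\left(8k-\tfrac i{12}+\tfrac43\right)\le a(8k-1).$$
Now (P4) gives $8ka\le(8k-1)a+4\log(d^2w)$. ∎

## 4. Finding a crossing with few queries

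An *edge* is a pair of distinct positions of the same colour. Two sets of $m$ edges form an *$m$-crossing* if they can be named $E,E'$ so that
$$\text{left ends of }E\;<\;\text{left ends of }E'\;<\;\text{right ends of }E\;<\;\text{right ends of }E',$$
where each inequality holds for all points of the two sets.

Consider the following game for a known set $T_0\subseteq[d]$. In each step we name a point $p\in T_0$ whose colour has not been used before. An adversary answers with any edge $\{p,q\}$.

**Lemma 7.** Suppose $d>\ell$, $|T_0|>\rho d$ and $\ell\ge16000\,mL^4/\rho^2$, where $L=\lceil\log d\rceil$. Then there is a strategy that always obtains an $m$-crossing among the answers.

*Proof.* Divide $[d]$ into $n=\lceil d/\ell\rceil$ consecutive *blocks* of length $\ell$, the last possibly shorter, and number them $1,\dots,n$. The *length* of an edge is the difference of its two block numbers. Its *scale* is the $i\in\{0,\dots,L-1\}$ for which the length lies in $[2^i,2^{i+1})$.

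**Good blocks.** Let $G_0$ be the set of blocks containing at least $\rho\ell/4$ points of $T_0$. Since $|T_0|>\rho n\ell/2$, we have $|G_0|\ge\rho n/4$. Put $\eta=\rho/(10L)$ and define
$$G_{i+1}=\{v\in G_i:\ |I\cap G_i|\ge\eta|I|\text{ for every interval }I\subseteq[n]\text{ containing }v\}.$$
The set $G_i\setminus G_{i+1}$ is covered by intervals in which $G_i$ has density less than $\eta$. A minimal subcover covers each block at most twice, so $|G_i\setminus G_{i+1}|\le2\eta n$. Therefore $|G_L|\ge\rho n/4-\rho n/5>0$.

**Probes.** Put $K=\lceil12/\eta\rceil$ and $U=2m(2K+3)$. To *probe* a block $v\in G_0$, query $2LU$ points of $T_0$ in it. Keep $U$ answers having the same scale and the same direction, left or right. These form the *fan* at $v$.

If $2m$ edges of a fan end in one block, they are translates of each other. The first $m$ and the last $m$ then form an $m$-crossing, and we stop. So we may assume throughout:

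$(*)$ Fewer than $2m$ edges of a fan end in any one block.

**Rounds.** We maintain a distinguished fan, the *wall*. If it has scale $i$, its starting block $v$ belongs to $G_{i+1}$. The first wall is obtained by probing any block of $G_L$.

Write $\Lambda=2^i$. Let $J$ be the $\Lambda-1$ blocks immediately next to $v$ in the direction of the wall. Every wall edge passes over all of $J$.

The wall ends in at most $\Lambda$ blocks, so $(*)$ gives $\Lambda>U/(2m)>12/\eta$. Let $v_1<\dots<v_t$ be the elements of $J\cap G_i$. Applying the definition of $G_{i+1}$ to the interval $J\cup\{v\}$ gives $t\ge\eta\Lambda-1$. Hence $t-1\ge\eta\Lambda/2$ and
$$K(t-1)\ge6\Lambda. \tag{2}$$

During the round we probe some of the blocks $v_j$. Two outcomes end the round immediately.

- *The new fan has scale $i'<i$.* Make it the wall and begin a new round. This is allowed because $G_i\subseteq G_{i'+1}$.
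- *The new fan has scale greater than $i$.* Its edges start in $J$, have one direction, and have length at least $2\Lambda$. They therefore end outside the interval of blocks spanned by the wall. Any $m$ edges from each of the two fans form an $m$-crossing, and we stop.

Suppose instead that every probe in the round has scale $i$. Then all edges of these fans end outside $J$. For such an edge ending in block $b$, put $\lambda=b$ if it goes right and $\lambda=b+6\Lambda$ if it goes left. All these values lie in $(\min J,\ \min J+6\Lambda)$, and right-going edges have smaller values than left-going edges.

Let $\mu_j$ be the $(U/2)$-th smallest value in the fan at $v_j$. Probe $v_1$ and $v_t$. By (2), the inequality
$$\mu_j-\mu_{j'}\le K(j'-j)$$
holds for $(j,j')=(1,t)$. If it holds for a pair and we probe the middle index, it holds for one of the two halves. After at most $L$ further probes we obtain $j$ with $\mu_j-K\le\mu_{j+1}$.

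By $(*)$, at least $U/2-2m(K+1)=m$ edges of the fan at $v_j$ have $\lambda<\mu_j-K$. At least $m$ edges of the fan at $v_{j+1}$ have $\lambda\ge\mu_{j+1}$. Choose $m$ of each, and let $Y,Y'$ be their respective sets of end blocks. All $\lambda$-values of the first family are smaller than all those of the second, so one of the following holds:
$$v_j<v_{j+1}<Y<Y',\qquad Y<Y'<v_j<v_{j+1},\qquad Y'<v_j<v_{j+1}<Y.$$
Each case is an $m$-crossing.

**Number of colours used.** There are at most $L$ rounds, so there are at most $1+L(L+2)\le4L^2$ probes. Also $U\le490\,mL/\rho$. The total number of queries is thus at most
$$8L^3U\le4000\,mL^4/\rho\le\rho\ell/4.$$
Every probed block contains at least $\rho\ell/4$ points of $T_0$, all of different colours. So an unused colour is available for every query. ∎

## 5. From exchanges to a box

A family $\mathcal B$ has the *exchange property* if, for every $T\in\mathcal B$ and $p\in T$, there is $q\notin T$ of the same colour as $p$ with $T-p+q\in\mathcal B$.

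**Proposition 8.** There is an absolute constant $C_1$ with the following property. Let $\mathcal B$ have the exchange property, and let $T_0\in\mathcal B$ satisfy $|T_0|>\rho d$. If $a\ge\log d$ is an integer and
$$\ell\ge C_1\,\rho^{-2}\,a\,(\log d)^4\log(2\ell),$$
then $\mathcal B$ contains a box of size $a$ around $T_0$.

*Proof.* An exchange is possible at $T_0$, so $d>\ell$. Put
$$r=2k,\qquad \Gamma=(\ell+1)^{2a},\qquad h=\lceil5r\log d+r\log(2\Gamma)\rceil+1,\qquad m=kr^3h.$$
There are at most $\Gamma$ sets of at most $2a$ colours. Since $m=O(a\log(2\ell))$, Lemma 7 applies if $C_1$ is large enough.

**Step 1: a binary tree.** Each node carries a set in $\mathcal B$, and the root carries $T_0$. At a node carrying $T$, let $p$ be the next query of the strategy, given the edges labelling the node's ancestors. Its colour is unused, so $p\in T$. Choose $q$ by the exchange property and label the node with the edge $\{p,q\}$. Its child $0$ carries $T$, and its child $1$ carries $T-p+q$.

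Once the strategy stops, continue with unlabelled nodes that leave the set unchanged, so that the tree is complete of depth $\ell$. Along any root-to-leaf path:

- the labels have distinct colours;
- the labels include an $m$-crossing;
- the set $T$ at the leaf has $T\triangle T_0$ equal to the union of the labels at which the path takes branch $1$.

Probabilities below refer to a uniformly random leaf.

**Step 2: a common pattern.** We use the following fact. Given $r$ disjoint sets of integers, each of size at least $rh'$, one can choose $h'$ elements from each so that the chosen sets have disjoint convex hulls. To do so, scan from the left until some set has $h'$ scanned elements. Choose these, discard that set and all scanned elements, and repeat. Each remaining set loses fewer than $h'$ elements per step.

For a given leaf, split each half of its $m$-crossing into $k$ parts of size $r^3h$. Apply the fact three times: to left ends, to right ends, and to depths in the tree. We obtain $r$ parts of size $h$. The convex hulls of their left ends and of their right ends form a crossing pattern.

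Number the parts in order of depth. There are $0=t_0<t_1<\dots<t_r=\ell$ such that part $i$ occurs at depths in $[t_{i-1},t_i)$.

The numbered pairs of intervals and the numbers $t_i$ can be chosen in at most $d^{5r}$ ways. Fix a choice shared by a set $\mathcal E_r$ of leaves with probability at least $d^{-5r}$. Say that a node has *type $i$* if its edge joins the two intervals of the $i$-th pair. For each $i$, the path to a leaf of $\mathcal E_r$ has at least $h$ nodes of type $i$ at depths in $[t_{i-1},t_i)$.

**Step 3: counting shattered sets.** Let $A$ be a set of colours. A downward path *realizes $u\in\{0,1\}^A$ with type $i$* if every $c\in A$ is the colour of a type-$i$ node that the path leaves by branch $u_c$.

Fix $i$ and a set $\mathcal W$ of nodes at depth $t_i$. Say that $A$ is *shattered from $\nu$* if every $u\in\{0,1\}^A$ is realized with type $i$ by some path from $\nu$ to $\mathcal W$. Subsets of shattered sets are shattered. Let $S(\nu)$ be the number of sets shattered from $\nu$. We claim that
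$$S(\nu)\ \ge\ \mathbb E\left[\mathbf 1_{\text{the path ends in }\mathcal W}\cdot2^{\,\text{number of type-}i\text{ nodes that it leaves}}\right], \tag{3}$$
for a uniformly random path from $\nu$ to depth $t_i$.

At depth $t_i$, both sides equal $\mathbf 1_{\nu\in\mathcal W}$. Otherwise let $\nu_0,\nu_1$ be the children of $\nu$. A set shattered from either child is shattered from $\nu$, so $S(\nu)\ge\frac12(S(\nu_0)+S(\nu_1))$.

Suppose $\nu$ has type $i$ and colour $c$. No set shattered from a child contains $c$, because colours do not repeat along a path. If $A$ is shattered from both children, then $A\cup\{c\}$ is also shattered from $\nu$. Hence $S(\nu)\ge S(\nu_0)+S(\nu_1)$ in this case. This proves (3) by induction.

**Step 4: choosing the colours.** For $i=r,r-1,\dots,0$ we construct a set of leaves $\mathcal E_i\subseteq\mathcal E_r$ and sets $A_{i+1},\dots,A_r$ of $2a$ colours with two properties.

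(a) $\Pr(\mathcal E_i)\ge\varepsilon_i:=d^{-5r}(2\Gamma)^{i-r}$.

(b) Let $\nu$ be the depth-$t_i$ ancestor of a leaf of $\mathcal E_i$. For every choice of $u^j\in\{0,1\}^{A_j}$ for $j>i$, some path from $\nu$ to a leaf realizes each $u^j$ with type $j$.

Both hold for $i=r$. Suppose they hold for some $i\ge1$, and let $\mathcal W$ be the set of depth-$t_i$ ancestors of $\mathcal E_i$.

Call a node $\nu$ at depth $t_{i-1}$ *useful* if $\Pr(\mathcal E_i\mid\nu)\ge\varepsilon_i/2$. The leaves of $\mathcal E_i$ below useful nodes have probability at least $\varepsilon_i/2$. For a useful node, (3) and the choice of $h$ give
$$S(\nu)\ge2^h\varepsilon_i/2>\Gamma.$$
So some set of exactly $2a$ colours is shattered from $\nu$. Choose one such set for each useful node.

There are at most $\Gamma$ possible choices. Thus one set $A_i$ is chosen above a subset $\mathcal E_{i-1}\subseteq\mathcal E_i$ of probability at least $\varepsilon_i/(2\Gamma)=\varepsilon_{i-1}$. Property (b) follows by concatenating a path to $\mathcal W$ with a path supplied by the induction hypothesis.

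For $i=0$, every assignment to $A_1,\dots,A_r$ is realized by a root-to-leaf path. These sets are disjoint, since a colour occurs at most once on a path and a node has at most one type. By the third property in Step 1, the sets at these leaves witness a box of size $a$. ∎

## 6. Proof of the multiplicity estimate

Write
$$\widetilde P(y)=P(y_1+\alpha_{c(1)},\dots,y_d+\alpha_{c(d)})=\sum_T\gamma_T(\alpha)\,y^T.$$
Over $K(\alpha)$ this polynomial is nonzero and has width at most $s$. Since $P$ is multilinear, $\gamma_T$ is the partial derivative $\partial_TP$ evaluated at $(\alpha_{c(p)})_p$. The chain rule gives, in every characteristic,
$$\frac{\partial\gamma_T}{\partial\alpha_c}=\sum_{q\notin T,\ c(q)=c}\gamma_{T+q}. \tag{4}$$

Let $e$ be the least size of a set $T$ with $\gamma_T\ne0$, and suppose that $e>\rho d$. Let $n(T)\in\mathbb N^\ell$ be the vector of colour counts of $T$. Among the sets of size $e$ with $\gamma_T\neq0$, choose $T_0$ to maximize the Euclidean norm of $n(T_0)$. Put
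$$\mathcal B=\{T:\ \gamma_T\ne0,\ n(T)=n(T_0)\},\qquad P^*=\sum_{T\in\mathcal B}\gamma_T\,y^T .$$
The family $\mathcal B$ is balanced by definition.

**It has the exchange property.** Let $p\in T\in\mathcal B$. Then $\gamma_{T-p}=0$ by minimality of $e$. Apply (4) to $T-p$ and the colour $c(p)$. The resulting sum is zero and contains the nonzero term $\gamma_T$. It must contain another nonzero term $\gamma_{T-p+q}$, with $q\notin T$ and $c(q)=c(p)$.

**The polynomial $P^*$ has small width.** Give position $p$ the positive weight $\omega_p=d^2+1-n(T_0)_{c(p)}$. The weight of a set $T$ is
$$(d^2+1)|T|-\langle n(T_0),n(T)\rangle.$$
The inner product lies in $[0,d^2]$, so a set of least weight in the support of $\widetilde P$ has size $e$. By Cauchy–Schwarz and the choice of $T_0$, the sets of least weight are exactly the members of $\mathcal B$.

Thus $P^*$ is the coefficient of a power of $\tau$ in $\widetilde P(\tau^{\omega_1}y_1,\dots,\tau^{\omega_d}y_d)$. This polynomial has degree at most $d(d^2+1)$ in $\tau$. Interpolation over the infinite field $K(\alpha)$ shows that $P^*$ has width at most $3d^3s$.

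**Conclusion.** An exchange exists, so $d\ge2$. Take
$$a=\lfloor4\log(3d^5s)\rfloor+1=O(\log(sd)).$$
If $C_0$ is large enough, Proposition 8 gives a box of size $a$ in $\mathcal B$. Proposition 6 then gives $a\le4\log(3d^5s)$, a contradiction. This proves Theorem 4. ∎

## 7. The generator

It suffices to prove Theorem 1 for two variables. Replacing the $N$ variables by distinct words of length $\lceil\log N\rceil$ in $x_0,x_1$ preserves nonzeroness and gives size and degree $O(N\log N)$.

So let $0\ne f\in\mathbb F\langle x_0,x_1\rangle$ have degree and circuit size at most $N$. The *order* of a nonzero polynomial is the least length of one of its monomials.

### Parameters

Let $\beta_0\ge2$ be a sufficiently large absolute constant. Let $\beta\ge\beta_0$ be least such that $b=2^\beta$ satisfies $b^4\ge\log N$. Put
$$\ell=b^{24},\qquad\rho=\frac1{b(\beta+1)},\qquad R=\Big\lfloor\frac{\log N}{\beta-1}\Big\rfloor+1,\qquad s^*=N(b\ell)^{4R}.$$
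Then $(b/2)^R>N$ and $b^R\le bN^2$. Consequently
$$\log(s^*N)\le202\log N+100\beta\le302\,b^4.$$

For $d\le N$ and $s\le s^*$, the right side of the hypothesis of Theorem 4 is $O(\beta^3b^{22})$, with an implied constant independent of $\beta_0$. We fix $\beta_0$ so that this is at most $\ell=b^{24}$. Theorem 4 then applies to all such $d$ and $s$.

### A compressing transducer

For $0\le i<b$, let $\mathrm{bin}(i)$ be the $\beta$-digit binary expansion of $i$, written as a word in $x_0,x_1$. Define $b\times b$ matrices $E_0,E_1$, indexed from $0$, whose only nonzero entries are
$$E_0[i,i+1]=1\quad(i<b-1),\qquad E_0[b-1,0]=x_0,\qquad E_1[i,0]=x_1\,\mathrm{bin}(i).$$

Consider a word $u=x_0^{a_0}x_1x_0^{a_1}\cdots x_1x_0^{a_t}$. Row $0$ of $u(E_0,E_1)$ has exactly one nonzero entry. It lies in column $a_t\bmod b$ and equals
$$\mathrm{enc}(u)=\Big(\prod_{j=0}^{t-1}x_0^{\lfloor a_j/b\rfloor}\,x_1\,\mathrm{bin}(a_j\bmod b)\Big)\,x_0^{\lfloor a_t/b\rfloor}.$$
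This word can be parsed uniquely from left to right, so together with its column it determines $u$. Moreover,
$$|\mathrm{enc}(u)|\le|u|/b+(\beta+1)t.$$

Let $Z$ be the cyclic shift matrix on $\mathbb Z/\ell$, with $Z[c,c+1]=1$. Define the $b\ell\times b\ell$ matrices
$$M_0(\alpha;x)=Z\otimes E_0,\qquad M_1(\alpha;x)=Z\otimes E_1+\big(\mathrm{diag}(\alpha_c)_c\,Z\big)\otimes E_0 .$$

**Lemma 9.** Let $g\ne0$ be a polynomial over a field $K$, with order $d\le N$ and circuit size $s\le s^*$. Then some entry of $g(M_0,M_1)$ is a nonzero polynomial over $K(\alpha)$ with order at most $2d/b$ and circuit size at most $(b\ell)^4s$.

*Proof.* Let $\tilde g=\sum_u\tilde g_u\,u$ be obtained from $g$ by replacing each $x_1$ in position $p$ of a monomial by $x_1+\alpha_{c(p)}x_0$. On each homogeneous component, this is exactly the shift in Theorem 4. So $\tilde g_u\ne0$ for some word $u$ of length $d$ with at most $\rho d$ occurrences of $x_1$. For $d=0$, take the empty word.

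The entry of $g(M_0,M_1)$ in row $(1,0)$ and column $(c,i)$ is $\sum\tilde g_{u'}\,\mathrm{enc}(u')$. The sum is over words $u'$ with $|u'|+1\equiv c\pmod\ell$ on which the transducer ends in column $i$. These words have distinct encodings, so nothing cancels.

Some entry therefore contains the monomial $\mathrm{enc}(u)$. Its length is at most $d/b+(\beta+1)\rho d=2d/b$.

Simulating one gate on $b\ell\times b\ell$ matrices takes $O((b\ell)^3)$ gates, including for input gates. This is at most $(b\ell)^4$ for large $\beta_0$. ∎

### Proof of Theorem 1

Take independent tuples of variables $\alpha^{(1)},\dots,\alpha^{(R)}$. Let $X^{(R)}$ be the pair of $1\times1$ zero matrices. For $j=R,\dots,1$ define
$$X^{(j-1)}_e=M_e\big(\alpha^{(j)};X^{(j)}_0,X^{(j)}_1\big),\qquad e\in\{0,1\},$$
where each entry of $M_e$ is evaluated to a matrix block. Our generator is $X=X^{(0)}$.

Put $f_0=f$ and apply Lemma 9 successively. At step $j$ the base field is $\mathbb F(\alpha^{(1)},\dots,\alpha^{(j-1)})$. We obtain a nonzero entry $f_j$ of
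$$f_{j-1}\big(M_0(\alpha^{(j)};x),M_1(\alpha^{(j)};x)\big)$$
with order at most $N(2/b)^j$ and circuit size at most $N(b\ell)^{4j}\le s^*$.

The order of $f_R$ is less than 1, so $f_R(0,0)\ne0$. By construction, $f_j(X^{(j)})$ is a block of $f_{j-1}(X^{(j-1)})$. Hence $f(X)\ne0$.

It remains to check the parameters.

- The dimension of $X$ is $(b\ell)^R\le(bN^2)^{25}$.
- The number of variables is $\ell R=O(\log^7N)$.
- If the entries of $X^{(j)}$ have degree at most $\Delta_j$, then those of $X^{(j-1)}$ have degree at most $(\beta+1)\Delta_j+1$. So the entries of $X$ have degree at most $(\beta+2)^R\le b^R\le bN^2$.
- The recursion evaluates $X$ with $N^{O(1)}$ ring operations. ∎

### Proof of Corollary 3

For a nonterminal $A$, let $f_{A,e}$ be the sum of all words of length $e$, each weighted by its number of parse trees from $A$. For $e\ge2$,
$$f_{A,e}=\sum_{A\to BB'}\ \sum_{0<j<e}f_{B,j}\,f_{B',e-j}.$$
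This is a circuit of polynomial size. Check the empty word directly. For each $1\le e\le D$, apply Corollary 2 over $\mathbb Q$ to the difference of the two start polynomials.

On the integer grid, the entries of $X$ have polynomial bit length, because $(\beta+2)^R=N^{O(1)}$. The same then holds for the entries of all the matrices $f_{A,e}(X)$. So the test takes quasipolynomially many bit operations. ∎

## 8. What remains open

The constants and the exponent 8 have not been optimized, but the method does not give polynomial-size hitting sets. It also does not settle the question from [BW] of testing circuits of exponential degree in randomized polynomial time.

## References

- **[AJS]** V. Arvind, P. S. Joglekar, S. Srinivasan. Arithmetic circuits and the Hadamard product of polynomials. FSTTCS 2009.
- **[AMS]** V. Arvind, P. Mukhopadhyay, S. Srinivasan. New results on noncommutative and commutative polynomial identity testing. CCC 2008; arXiv:0801.0514.
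- **[ASS]** M. Agrawal, C. Saha, N. Saxena. Quasi-polynomial hitting-set for set-depth-Δ formulas. STOC 2013.
- **[B+]** S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri, A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436.
- **[BW]** A. Bogdanov, H. Wee. More on noncommutative polynomial identity testing. CCC 2005.
- **[FS]** M. A. Forbes, A. Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. FOCS 2013; arXiv:1209.2408.
- **[HWY]** P. Hrubeš, A. Wigderson, A. Yehudayoff. Non-commutative circuits and the sum-of-squares problem. J. Amer. Math. Soc. 24, 2011.
- **[KI]** V. Kabanets, R. Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. Computational Complexity 13, 2004.
- **[LLS]** G. Lagarde, N. Limaye, S. Srinivasan. Lower bounds and PIT for non-commutative arithmetic circuits with restricted parse trees. Computational Complexity 28, 2019.
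- **[LMP]** G. Lagarde, G. Malod, S. Perifel. Non-commutative computations: lower bounds and polynomial identity testing. Chicago J. Theoret. Comput. Sci., 2019.
- **[Lu]** Z. Lu. Explicit matrix hitting points for noncommutative algebraic branching programs. arXiv:2610.37677.
- **[Mak]** V. Makarov. Cocke–Younger–Kasami–Schwartz–Zippel algorithm and relatives. arXiv:2212.03861.
- **[Nis]** N. Nisan. Lower bounds for non-commutative computation. STOC 1991.
- **[OAI1]** OpenAI. One rational matrix hitting point for noncommutative formulas. Preprint, September 2026.
- **[OAI2]** OpenAI. Preprints on arithmetic circuit complexity, November 2026. Cited in [Raz] as [OAI26a, Theorem 1.1] and [OAI26b, Theorem 3.1].
- **[Paj]** A. Pajor. *Sous-espaces $\ell_1^n$ des espaces de Banach.* Hermann, 1985.
- **[Raz]** R. Raz. Exponential lower bounds for non-commutative circuits. arXiv:2612.06725.
- **[RS]** R. Raz, A. Shpilka. Deterministic polynomial identity testing in non-commutative models. Computational Complexity 14, 2005.
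- **[ST]** R. Saptharishi, A. Tengse. Quasipolynomial hitting sets for circuits with restricted parse trees. FSTTCS 2018.
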